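# The Swiss cheese picture for a random walk conditioned on a small range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We condition simple random walk on $\mathbb Z^d$, $d\ge3$, to visit at most $bn$ sites in $n$ steps, where $b$ is below the typical value. We prove the "Swiss cheese" picture proposed by van den Berg, Bolthausen and den Hollander. For every $d$ and $b$ the optimal profile $\varphi$ is unique, and the range looks locally like random interlacements at level $\varphi^2$. For $d=3,4$, and for $d\ge5$ with $b$ below a threshold, the rescaled walk converges to an explicit diffusion. Above the threshold, the walk folds during a single time interval, whose position is uniformly distributed. The main tool is a ratio limit theorem for the large deviation probabilities.

## 1. Introduction

Let $S$ be simple random walk on $\mathbb Z^d$, $d\ge 3$, started at $0$. Let $\mathcal R[\mathcal J]$ be its trace during the time set $\mathcal J$, and put $\mathcal R=\mathcal R[0,n]$ and $R_n=|\mathcal R|$. Then $R_n/n\to\kappa$, the escape probability. With $G(s)=s-1+e^{-s}$, define
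$$\mathcal E(\varphi)=\frac1{2d}\int|\nabla\varphi|^2,\qquad M(\varphi)=\int\varphi^2,\qquad \Gamma(\varphi)=\int G(\kappa\varphi^2).$$
The theorem of van den Berg, Bolthausen and den Hollander [4], adapted to the lattice by Phetpradap [16], states that for $0<b<\kappa$,
$$\lim_{n\to\infty} n^{\frac2d-1}\log P(R_n\le bn)=-I(b)<0,\qquad I(b)=\inf\{\mathcal E(\varphi):M(\varphi)=1,\ \Gamma(\varphi)\ge\kappa-b\}.\tag{1.1}$$

The authors of [4] predicted that the conditioned path follows a drift $\nabla\varphi/\varphi$ on scale $n^{1/d}$ and leaves holes of size one. For $d\geq5$ and $b$ near $\kappa$, they predicted that it does so for only part of the time. They left all pathwise statements open. The best previous results are as follows.

- Asselah and Schapira [1, 3] showed that part of the path lies in a ball-like set. For $d=3$ and small $\varepsilon=\kappa-b$, they proved a form of time homogeneity on windows of length of order $\varepsilon n$ [2]. They expected it on windows of length $n^\alpha$ for all $\alpha>2/3$. They described time inhomogeneity for $d\ge5$ as out of reach, because the competing scenarios differ only by polynomial factors.
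- Erhard and Poisat [11] proved uniqueness of the minimiser for almost every $b$ if $d=3$, and for almost every $b<2\kappa/d$ if $d\ge4$. For these $b$ they proved that the occupation measure of a skeleton of the walk concentrates near $\varphi^2$, modulo shifts.
- The local link with random interlacements was conjectural; see [19]. It has been established for explicitly tilted or confined walks [7, 5].

### Results

Write $\mathcal L=\Delta/2d$.

**Theorem 1 (profile).** For every $d\ge3$ and $b\in(0,\kappa)$, the problem
$$\inf\{\mathcal E(\varphi):\varphi\in H^1,\ \varphi\ge0,\ M(\varphi)\le1,\ \Gamma(\varphi)\ge\kappa-b\}$$
has value $I(b)$ and a unique minimiser up to translation. The centred minimiser $\varphi$ is smooth, positive and strictly radially decreasing, and
$$\mathcal L\varphi=(\mu U-\lambda)\varphi,\qquad U=\kappa e^{-\kappa\varphi^2}.\tag{1.2}$$
Here $I,\lambda,\mu$ are positive continuous functions of $b$. There is $b_c\in(0,\kappa]$, with $b_c=\kappa$ exactly when $d\le4$, such that the mass $\theta=M(\varphi)$ satisfies:

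- if $b<b_c$, then $\theta=1$ and $\lambda<\mu\kappa$;
- if $b\ge b_c$, then $\theta=(\kappa-b)/(\kappa-b_c)$ and $\lambda=\mu\kappa$.

Throughout, $(n,r)$ runs along any sequence with $n\to\infty$ and $r/n\to b\in(0,\kappa)$. Set
$$N=n^{1/d},\quad a=n/N^2,\quad Z=Z(n,r)=P(R_n\le r),\quad Q=P(\,\cdot\mid R_n\le r).$$

Let $\chi_0(x)=(1-|x|)_+$. The *centre* $\zeta\in\mathbb Z^d$ of the path is the lexicographically first maximiser of $x\mapsto\sum_k\chi_0((S_k-x)/N)$. Put $X^k_t=(S_{k+tN^2}-\zeta)/N$, linearly interpolated. For finite nonempty $K\subset\mathbb Z^d$ and $T>0$, define
$$L=\frac1n\sum_{k\le n}\delta_{X^k_0},\qquad V^K=\frac1n\sum_{x:\,(x+K)\cap\mathcal R\ne\emptyset}\delta_{(x-\zeta)/N},\qquad \pi_T=\frac1n\sum_{k\le n-TN^2}\delta_{X^k|_{[0,T]}}.$$
Let $\|\nu\|_*$ be the supremum of $|\nu(f)|$ over $1$-Lipschitz $f$ supported in some unit ball. We identify densities with measures.

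Let $W_x$ be the law of Brownian motion with generator $\mathcal L$. Let $W^{xy}_T$ be its unnormalised bridge, so that $W_x=\int W_T^{xy}dy$ on $C[0,T]$. Let $P^\varphi_x$ be the law of the diffusion
$$dX_t=d^{-1/2}\,dB_t+d^{-1}\nabla\log\varphi(X_t)\,dt .$$
Put $A(w)=\int_0^TU(w_s)ds$. By (1.2), the stationary measure of the diffusion on $C[0,T]$, of mass $\theta$, is
$$\Pi_T=\int\varphi^2(x)P_x^\varphi\,dx=\iint\varphi(x)\varphi(y)\,e^{\lambda T-\mu A}\,W_T^{xy}\,dx\,dy.\tag{1.3}$$
Random interlacements $\mathcal I^u$ are characterised by $P(\mathcal I^u\cap K=\emptyset)=e^{-u\operatorname{cap}K}$, where $\operatorname{cap}\{0\}=\kappa$.

**Theorem 2 (the Swiss cheese).** Fix $K$, $T$ and $\eta>0$. Let $F$ be bounded and continuous on $C[0,T]$, and vanish when $w_0$ is outside a compact set. There is $c>0$ such that for large $n$, with $Q$-probability at least $1-e^{-ca}$,
$$\|L-\varphi^2\|_*+\|V^K-(1-e^{-\varphi^2\operatorname{cap}K})\|_*+|\pi_T(F)-\Pi_T(F)|\le\eta .$$

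**Theorem 3 (ratio limit).** If $m/N^2\to t\in\mathbb R$ and $j/N^2\to s\in\mathbb R$, then
$$Z(n+m,r+j)/Z(n,r)\to e^{-\lambda t+\mu s}.$$
In particular, under $Q$, $(r-R_n)/N^2$ converges to the exponential law of rate $\mu$.

**Theorem 4 (homogeneous phase).** Let $b<b_c$, which covers every $b$ when $d=3,4$. Under $Q$:

1. For large $n$ and all $x>0$, $\sup_kQ(|S_k-\zeta|>xN)\le Ce^{-cx}+e^{-ca}$.
2. $X^0$ converges in law to the diffusion $X$ with initial density $\varphi/\int\varphi$. Thus $S_{tN^2}/N\Rightarrow X_t-X_0$ and $\zeta/N\Rightarrow-X_0$. If $\min(k,n-k)/N^2\to\infty$, then $X^k$ converges to the stationary diffusion.
3. If $z_n\in\mathbb Z^d$ and $z_n/N\to x\ne0$, then $\mathcal R-z_n$ converges locally in law to random interlacements at the random level $\varphi^2(x+X_0)$.
4. Let $N^2\log n\ll m\ll n$ and let $f$ be bounded and Lipschitz. In probability, uniformly over all intervals $\mathcal J\subset[0,n]$ of length $m$,
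$$\frac1m\sum_{k\in \mathcal J}f(X_0^k)\to\int f\varphi^2,\qquad\frac{|\mathcal R[\mathcal J]\cap\mathcal R[[0,n]\setminus\mathcal J]|}{m}\to\kappa\int\varphi^2(1-e^{-\kappa\varphi^2}).$$

For $d=3$, part 4 gives the homogeneity expected in [2], in the form of a law of large numbers.

**Theorem 5 (inhomogeneous phase).** Let $d\ge5$ and $b>b_c$. Under $Q$, in law for the vague topology on $[0,1]\times\mathbb R^d$,
$$\frac1n\sum_{k\le n}\delta_{(k/n,\,X_0^k)}\ \Rightarrow\ \mathbf 1_{[\alpha,\alpha+\theta]}(t)\,dt\otimes\theta^{-1}\varphi^2(x)\,dx,$$
where $\alpha$ is uniform on $[0,1-\theta]$.

So the walk folds exactly once. In contrast with the heuristic of [4, §1.5], it does not start folding at time $0$. At the single value $b=b_c$, $d\ge5$, we claim only Theorems 1–3.

Theorem 2 is proved by large deviation arguments. We then exchange pieces of path at a uniformly chosen time to obtain Theorem 3, in the spirit of Kesten's passage from patterns to ratio limits [12]. This gives the precision needed for Theorems 4 and 5.

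We freely use Donsker's theorem for walks and bridges, the local central limit theorem, and Gaussian bounds for the transition probabilities $p_k(x)$ [13]. Constants $c,C$ never depend on $n$.

## 2. The variational problem

Put $p=d/(d-2)$. Let $\mathbb G=(0,\kappa)$ if $d\le4$ and $\mathbb G=[0,\kappa)$ if $d\ge5$. For $\gamma\in\mathbb G$, let
$$\Phi(\gamma)=\sup\{\Gamma(\psi)-\gamma M(\psi):\psi\in H^1,\ \mathcal E(\psi)=1\}.$$
Sobolev's inequality gives
$$\Gamma(\psi)\le\varepsilon M(\psi)+C_\varepsilon\mathcal E(\psi)^p,\tag{2.1}$$
with $\varepsilon=0$ allowed if $d\ge5$. So $\Phi<\infty$, and $\Phi(0)$ is unchanged if $H^1$ is replaced by $\dot H^1$. A high and wide plateau shows that $\Phi>0$. By dilation,
$$\Gamma(\psi)-\gamma M(\psi)\le\Phi(\gamma)\,\mathcal E(\psi)^p\qquad\text{for all }\psi.\tag{2.2}$$

**Lemma 2.1.** For $\gamma\in\mathbb G$ there is a unique nonnegative maximiser $\psi_\gamma$ up to translation. The quantities $\Gamma(\psi_\gamma)$ and $M(\psi_\gamma)$ are continuous on $\mathbb G$. If $d\le4$, then $M(\psi_\gamma)\to\infty$ as $\gamma\downarrow0$.

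*Proof. Existence.* Let $\psi_j$ be symmetric decreasing with $\mathcal E(\psi_j)=1$. Suppose that $d\ge5$ or that $M(\psi_j)$ is bounded. Then $\psi_j^2\le C|x|^{2-d}$, and in the second case also $\psi_j^2\le C|x|^{-d}$. We have $G(\kappa u^2)\le C\min(u^2,u^4)$. So Helly's theorem and dominated convergence give a subsequential limit along which $\Gamma$ converges, while $\mathcal E$ and $M$ are lower semicontinuous. By symmetrisation and (2.1), a maximiser exists (in $\dot H^1$ if $\gamma=0$).

By (2.2), all maximisers solve the same equation
$$p\Phi(\gamma)\mathcal L\psi+f(\psi)=0,\qquad f(u)=u(\kappa-\gamma-\kappa e^{-\kappa u^2}).$$
A symmetric decreasing maximiser is therefore smooth. By ODE uniqueness it is positive, with nonzero gradient off the origin. For such a profile, equality in the Pólya–Szegő inequality holds only for its translates (Brothers–Ziemer [6]). So every nonnegative maximiser is radial about some point.

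*Uniqueness for $\gamma>0$.* Where $f>0$, with $s=\kappa u^2$,
$$\frac{uf'(u)}{f(u)}=1+\frac{2s}{(1-\gamma/\kappa)e^s-1},$$
which is strictly decreasing. Serrin and Tang [17, Theorem 1] show that $\Delta u+f(u)=0$ has at most one positive radial solution vanishing at infinity, provided $f\le0$ on some $(0,u_0]$, and $f>0$ with $uf'/f$ nonincreasing on $(u_0,\infty)$. This applies here, as observed in [11]. The solution decays exponentially, since $f'(0)<0$.

*Uniqueness for $\gamma=0$.* We use the comparison method of Erbe and Tang [9]. After dilation, $u''+(d-1)u'/t+f(u)=0$. Start from $u\le Ct^{-(d-2)/2}$. Since $0<f(u)\le Cu^3$, two integrations improve a bound $t^{-\beta}$ with $\beta>1$, $3\beta\neq d$, to $t^{2-3\beta}+t^{2-d}$. Hence $u=O(t^{2-d})$, so $u\in H^1$, and $m=t^{d-1}|u'|$ increases to a finite limit.

Let $F(u)=\int_0^uf$. The function $h(u)=F(u)/(uf(u))=\int_0^1f(su)/f(u)\,ds$ is strictly increasing, because $uf'/f$ is strictly decreasing. So $k(t)=d\,h(u(t))-(d-2)/2$ is strictly decreasing. Define
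$$\tilde H=t^d\big(\tfrac12u'^2+F\big)-\tfrac{d-2}2mu,\qquad H=t^d\big(\tfrac12u'^2+F\big)-d\,mF/f .$$
Both vanish at $0$ and at $\infty$, and
$$\tilde H'=t^{d-1}uf\,k,\qquad H'=t^{d-1}u'^2\big(d(F/f)'-\tfrac{d-2}2\big).$$
Thus $\tilde H>0$. Where $k\le0$ we get $H=\tilde H-muk>0$. On the initial interval where $k>0$ we have $H'>0$, because $(F/f)'=(uh)'\ge h$. So $H>0$ on $(0,\infty)$.

Suppose $u_1(0)>u_2(0)$ for two such solutions. Use the height $u$ as the variable, and put $v_i=|u_i'|$ and $\rho=m_2/m_1$. Then
$$\frac{d\log\rho}{du}=f\,(v_1^{-2}-v_2^{-2}),\qquad \frac{d}{du}(\rho H_1-H_2)=H_1\frac{d\rho}{du}.$$
Let $(u_*,u_2(0))$ be the maximal interval on which $v_1>v_2$. There $\rho H_1-H_2$ is strictly decreasing, and it vanishes at the right end. So its limit at $u_*$ is positive.

If $u_*=0$, that limit is $0$, a contradiction. If $u_*>0$, then $v_1=v_2$ at $u_*$. The identity $d(v^2/2)/du=(d-1)v/t-f$ then forces $t_1\le t_2$ there. Since $H/m=t(v^2/2+F)/v-d\cdot F/f$, we get $\rho H_1\le H_2$ at $u_*$, again a contradiction.

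*Continuity.* The function $\Phi$ is finite, convex and lower semicontinuous on $\mathbb G$, hence continuous. Compactness and uniqueness give continuity of $\Gamma(\psi_\gamma)$, and hence of $M(\psi_\gamma)=(\Gamma(\psi_\gamma)-\Phi(\gamma))/\gamma$ for $\gamma>0$. At $\gamma=0$, optimality gives $M(\psi_\gamma)\le M(\psi_0)$, and Fatou's lemma concludes.

Finally let $d\le4$. If $M(\psi_\gamma)$ stayed bounded along some sequence $\gamma\to0$, a limit $\psi$ would maximise $\Gamma$ on $\{\mathcal E\le1\}$. But for $t<1$, the function $t\psi(t^{2/(d-2)}\cdot)$ has the same energy and a larger $\Gamma$, because $p\ge2$ and $G(s)/s^2$ is strictly decreasing. ∎

**Proof of Theorem 1.** Let $\beta(\gamma)=\Gamma(\psi_\gamma)/M(\psi_\gamma)\in(\gamma,\kappa)$. If $d\le4$, then $\beta(0+)=0$ by (2.1). Put $b_c=\kappa-\beta(0+)$.

If $b<b_c$, choose $\gamma>0$ with $\beta(\gamma)=\kappa-b$. Otherwise take $\gamma=0$. Let $\varphi$ be the dilate of $\psi_\gamma$ with $\Gamma(\varphi)=\kappa-b$. Its mass is the stated $\theta$.

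Let $(\varphi_j)$ be any countable family of nonnegative functions with $\sum M(\varphi_j)\le1$ and $\sum\Gamma(\varphi_j)\ge\kappa-b$. By (2.2),
$$\Phi(\gamma)\mathcal E(\varphi)^p=\kappa-b-\gamma\le\Phi(\gamma)\sum_j\mathcal E(\varphi_j)^p\le\Phi(\gamma)\Big(\sum_j\mathcal E(\varphi_j)\Big)^p.$$
Since $p>1$, we conclude:

> **(R)** $\sum_j\mathcal E(\varphi_j)\ge\mathcal E(\varphi)$. Equality forces one $\varphi_j$ to be a translate of $\varphi$ and all the others to vanish.

This proves uniqueness. To see that $\mathcal E(\varphi)=I(b)$, consider $(\varphi^2+\psi^2)^{1/2}$, where $\psi$ has mass $1-\theta$ and arbitrarily small energy.

Differentiating (2.2) at $\varphi$ gives (1.2), with $\mu=1/(p\Phi(\gamma)I(b)^{p-1})$ and $\lambda=\mu(\kappa-\gamma)$. The argument applies to any $\gamma\in\mathbb G$ with $\beta(\gamma)=\kappa-b$. Since $\varphi$ determines $\lambda$, $\mu$ and hence $\gamma$, the function $\beta$ is injective. So $\gamma,I,\lambda,\mu$ are continuous in $b$. ∎

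By Harnack's inequality and gradient estimates, $\nabla\log\varphi$ is bounded. The diffusion is thus conservative, and it is ergodic with invariant law $\varphi^2/\theta$. The decay of $\varphi$ gives $\int\varphi^2|\log\varphi|<\infty$. Writing $I=I(b)$, we get from (1.2) and (1.1)
$$\int(\lambda-\mu U)\varphi^2=I,\qquad Z=e^{-(I+o(1))a}.\tag{2.3}$$

## 3. Proof of Theorem 2

As in [4], we compare the range with a functional of a skeleton. Let $g_t$ be the heat kernel of $\mathcal L$. For $\varepsilon\in(0,1)$ and $\ell=\lfloor\varepsilon N^2\rfloor$, put
$$u_i(x)=\frac{\ell}{\varepsilon n}\int_{\varepsilon^2}^{\varepsilon}g_t\Big(\frac{x-S_{i\ell}}N\Big)dt,\qquad u^\varepsilon=\sum_{0\le i<\lfloor n/\ell\rfloor}u_i .$$
The function $u^\varepsilon(N\cdot)$ has integral at most $1$, and its Lipschitz constant is bounded in terms of $\varepsilon$.

**Lemma 3.1.** Fix $K$ and $B>0$. There is $C$ such that for each $\varepsilon$, all large $n$ and every $f:\mathbb Z^d\to[-1,1]$, with $P$-probability at least $1-e^{-Ba}$,
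$$\Big|\sum_{k\le n}f(S_k)-\sum_xf(x)u^\varepsilon(x)\Big|+\Big|\sum_xf(x)\big(\mathbf 1_{(x+K)\cap\mathcal R\ne\emptyset}-1+e^{-u^\varepsilon(x)\operatorname{cap}K}\big)\Big|\le C\sqrt\varepsilon\,n.$$

*Proof.* At a cost $C\varepsilon n$, we keep only the times in the intervals $(i\ell+\varepsilon\ell,(i+1)\ell]$. Let $h_i(x)$ indicate that the walk meets $x+K$ during the $i$-th interval, and let $q_i(x)=E[h_i(x)\mid\mathcal F_{i\ell}]$. The last-exit decomposition and the local limit theorem give $\sum_x|q_i-u_i\operatorname{cap}K|=o(\ell)$. Since $\max u_i\to0$, the same holds with $1-e^{-u_i\operatorname{cap}K}$ in place of $u_i\operatorname{cap}K$.

Put $y_i=\exp(-\operatorname{cap}K\sum_{j>i}u_j)$. Telescoping gives
$$e^{-u^\varepsilon\operatorname{cap}K}-\prod_i(1-h_i)=\sum_iy_i\,\big(h_i-1+e^{-u_i\operatorname{cap}K}\big)\prod_{j<i}(1-h_j).$$
So it remains to bound $\sum_i\sum_xf\,y_i(h_i-q_i)\prod_{j<i}(1-h_j)$.

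The array $y_i(x)$ is Lipschitz in $(i\ell/n,x/N)$. It exceeds $1-\varepsilon$ outside a bounded number of cubes of side $N$, which lie within distance $2n$ of the origin. Hence it is uniformly within $2\varepsilon$ of one of $n^{C(\varepsilon)}$ deterministic arrays with values in $[0,1]$. Making this replacement costs $C\varepsilon n$.

For each deterministic array, the sum is a martingale with increments at most $2|K|\ell$. By Azuma's inequality, its absolute value exceeds $\delta n$ with probability at most $2\exp(-\delta^2a/(8|K|^2\varepsilon))$. Take $\delta=C\sqrt\varepsilon$ and use a union bound. The first term in the lemma is handled by Azuma's inequality directly. ∎

Suppose Theorem 2 fails. By (2.3), along a subsequence, the paths with $R_n\le r$ that violate its conclusion have $P$-probability at least $e^{-(I+o(1))a}$.

We list countably many conditions. Each fails with $P$-probability at most $e^{-(I+c)a}$ for some $c>0$. Functions are drawn from fixed countable approximating families, and $\varepsilon,\delta$ are positive rationals. Each condition is imposed simultaneously for all $z,z_j\in\mathbb Z^d$ of norm at most $2n$, which costs a polynomial factor. A *test function* is a finite sum $f=\sum_jf_j((\cdot-z_j)/N)$ with $f_j\in C_c^\infty$ and disjoint supports.

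**(a)** The bound of Lemma 3.1, with $B=I+1$, holds for $K$ and for $\{0\}$, both for $f\equiv1$ and for test functions with $|f|\le1$.

**(b)** For nonnegative test functions,
$$-\frac1n\sum_{k<n}\sum_j\frac{\mathcal Lf_j}{1+f_j}\Big(\frac{S_k-z_j}N\Big)\le I+\delta .$$
To bound the failure probability, put $v=1+f$. The variable $\frac{v(S_n)}{v(S_0)}\prod_{k<n}\frac{v(S_k)}{(p_1*v)(S_k)}$ has mean one. Apply Taylor's formula and Markov's inequality. These test functions are those of Mukherjee and Varadhan [15].

**(c)** For $B\in\mathbb N$, let $\mathcal K_B\subset C[0,T]$ be a compact set that contains the rescaled free walk with probability at least $1-e^{-B}$ for all $n$. The fraction of $k$ with $X^k-X^k_0\notin\mathcal K_B$ is at most $C_T/B$.

**(d)** For $\tilde F$ bounded Lipschitz and $\chi\in C_c^\infty$ with values in $[0,1]$, put $\Psi(w)=\chi(w_0)(\tilde F(w)-\log W_{w_0}e^{\tilde F})$. Then
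$$\frac1n\sum_k\Psi\big((S_{k+\cdot N^2}-z)/N\big)\le TI+\delta .$$

For (c) and (d), split $k$ into residue classes modulo $\lceil TN^2\rceil$ and use the Markov property and the exponential Chebyshev inequality. In (c), the exponential moment of $B\mathbf 1_{\mathcal K_B^c}$ is at most $2$. In (d), that of $\Psi$ is at most $1+o(1)$ from every starting point, by Jensen's inequality and Donsker's theorem.

By diagonal selection, there is a deterministic sequence of paths that have $R_n\le r$, violate the conclusion, and eventually satisfy each condition. We show that this is impossible.

*The profile.* Apply the concentration-compactness decomposition (see [15]) to the rescaled occupation measure plus a summable mixture of the measures $u^\varepsilon(Nx)dx$. Along a subsequence, it gives at most countably many centres $z_j=z_j(n)$ with three properties:

- their mutual distances are $\gg N$;
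- around each of them the measure has a nonzero vague limit;
- unit balls far enough from sufficiently many of the centres have uniformly small mass.

Around $z_j$, let $\rho_j$, $v_j$ and $u_j^\varepsilon$ be subsequential limits of the occupation measure, the hitting measure for $K$, and $u^\varepsilon(N\cdot)$. The last convergence is locally uniform. By (a),
$$\sum_j\Big(\|\rho_j-u_j^\varepsilon\|_{TV}+\|v_j-1+e^{-u_j^\varepsilon\operatorname{cap}K}\|_{TV}\Big)\le C\sqrt\varepsilon .$$
Letting $\varepsilon\to0$, we see that $\rho_j$ has a density $\varphi_j^2$ and that $v_j=1-e^{-\varphi_j^2\operatorname{cap}K}$.

By (a) with $f\equiv1$ and the set $\{0\}$,
$$\frac1n\sum_xG(\kappa u^\varepsilon(x))\ge\kappa-b-C\sqrt\varepsilon-o(1).$$
The left side converges to $\sum_j\int G(\kappa u^\varepsilon_j)$, because $G(s)\le s^2$ and $u^\varepsilon$ is uniformly small away from the centres. Since $G$ is Lipschitz, $\sum_j\Gamma(\varphi_j)\ge\kappa-b$. Clearly $\sum_jM(\varphi_j)\le1$.

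The Donsker–Varadhan formula [8] says that the supremum of $-\int\psi^2\mathcal Lf/(1+f)$ over $0\le f\in C_c^\infty$ equals $\mathcal E(\psi)$ for $0\le\psi\in H^1$, and is infinite for other nonnegative $\psi\in L^2$. So (b) gives $\sum_j\mathcal E(\varphi_j)\le I$.

By (R), one $\varphi_j$ is a translate of $\varphi$ and the others vanish. Since $\chi_0*\varphi^2$ has a unique maximum at $0$, this translate is centred at $\zeta+o(N)$. Hence $\|L-\varphi^2\|_*\to0$. The claim for $V^K$ follows too, since far from $\zeta$ it is controlled by $|K|\,L$.

*The windows.* By (c), a subsequence of $\pi_T$ converges to a measure $\pi$, when tested against functions as in the theorem. Again by (c), every one-time marginal of $\pi$ is $\varphi^2$.

Let $\bar W=\theta^{-1}\int\varphi^2(x)W_x\,dx$, and let $\chi\uparrow1$ in (d). Jensen's inequality and the variational formula for relative entropy give $\theta\operatorname{Ent}(\pi/\theta\mid\bar W)\le TI$. On the other hand,
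$$\log\frac{d(\Pi_T/\theta)}{d\bar W}=\log\varphi(w_T)-\log\varphi(w_0)+\lambda T-\mu A(w),$$
and by (2.3) this has $\pi$-integral $TI$. Thus $\operatorname{Ent}(\pi/\theta\mid\Pi_T/\theta)\le0$, so $\pi=\Pi_T$. Our paths therefore satisfy the conclusion of the theorem, a contradiction. ∎

We will also use that each condition (c) holds with $Q$-probability at least $1-e^{-ca}$.

## 4. Proof of Theorem 3

Call a set $\Lambda\subset\mathbb Z^d$ *$\eta$-good* if
$$\Big\|\frac1n\sum_{x\in\Lambda}\delta_{x/N}-(1-e^{-\kappa\varphi^2})\Big\|_*\le\eta .$$

**Lemma 4.1.** Let $\Lambda$ be $o(1)$-good and $\ell/N^2\to T$. Then
$$N^{-2}|\mathcal R[0,\ell]\setminus\Lambda|-A(S_{\cdot N^2}/N)\to0$$
in probability, uniformly in the starting point. The same holds for bridges whose endpoints are $O(N)$ apart.

*Proof.* Count each site at its last visit. Replace "no later return" by "no return within $h$ steps", an event of probability $\kappa_h\downarrow\kappa$. This costs at most $(\kappa_h-\kappa)\ell+O(h)$ in $L^1$. The resulting sum differs from $\kappa_h\sum_k\mathbf 1_{S_k\notin\Lambda}$ by a centred variable of variance $O(h\ell)$.

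Put $g(x)=\mathbf 1_{x\notin\Lambda}-e^{-\kappa\varphi^2(x/N)}$. Goodness and the local limit theorem give $\sup_{z,\,j\le\ell}|E_z\sum_{k\le j}g(S_k)|=o(N^2)$. By the Markov property, $E_z(\sum_{k\le\ell}g(S_k))^2=o(N^4)$. This proves the first claim.

For a bridge, the first $\ell-\varepsilon N^2$ steps have bounded density with respect to the free walk. The remaining steps contribute $O(\varepsilon)$. ∎

The *exterior* of a window $[\sigma,\tau]$ is $(S_j)_{j\in[0,n]\setminus(\sigma,\tau)}$. Its *weight* is $(2d)^{-(n-\tau+\sigma)}$, and we write $\Lambda$ for its trace. Its centre is defined by the same rule as for a path.

A path or an exterior is *$\eta$-good* if, after centring, its trace is $\eta$-good and its occupation measure is within $\eta$ of $\varphi^2$ in $\|\cdot\|_*$. Given $\eta_1$, if $\eta$ and $\delta$ are small enough, then deleting or inserting at most $\delta n$ steps turns an $\eta$-good object into an $\eta_1$-good one. It also moves the centre by at most $\eta_1N$.

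Assume for the moment that
$$\limsup Z(n,r+uN^2)/Z<\infty\quad\text{for all }u\in\mathbb R.\tag{H}$$
Since $Z(n+m,j)\le Z(n,j)$ and $Z(n-m,j)\le Z(n,j+m)$, this remains true when $n$ is changed by $O(N^2)$ in the numerator.

**Step 1: gluing.** Take even $\ell\sim TN^2$ and $\ell'\sim T'N^2$, and put $n'=n-\ell+\ell'$. Every path of length $n'$ arises exactly once by inserting $\ell'$ steps into an exterior of $[k,k+\ell]$. By Theorem 2 and (H), there is $\eta_n\to0$ such that for each $u$, the exteriors that are not $\eta_n$-good contribute $o(Z)$ to $Z(n',r+uN^2)$.

Let $k$ be either deterministic or uniform in $[0,n-\ell]$. Let $H\in[0,1]$ be a function of the exterior. Give each $\eta_n$-good exterior a mass equal to $2N^{-d}Z^{-1}H$ times its weight. Let $\nu_n$ be the image of this measure under $(x,y,s)$, where $x,y$ are the centred and rescaled ends of the gap and $s=(|\Lambda|-r)/N^2$.

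A gap of size $O(N)$ is bridged with probability at least $cN^{-d}$, and bridging adds at most $\ell$ sites. So by (H), $\nu_n$ is locally bounded on $\mathbb R^{2d}\times[-\infty,\infty)$. Pass to a vague limit $\nu$, and write
$$\nu(dx\,dy\times[-\infty,s])=g(x,y,s)\,\mathfrak m(dx\,dy).$$
Here $\mathfrak m$ is a finite measure dominating Lebesgue measure, and $g$ is nondecreasing and right-continuous in $s$.

Let $F$ be bounded and Lipschitz on $C[0,T']$, and vanish unless both endpoints lie in a compact set. By Lemma 4.1 and the invariance principle for bridges, for all but countably many $u$,
$$Z^{-1}E\big[H\,F(X^k);\,R_{n'}\le r+uN^2\big]\to\int\mathfrak m(dx\,dy)\int W^{xy}_{T'}(dw)\,F(w)\,g(x,y,u-A(w)).\tag{4.1}$$
We can take the same $g$ for $T'$ and for $T$.

**Step 2: a functional equation.** Take $k$ uniform. Along a subsequence, $Z^{-1}E[H;R_{n'}\le r+uN^2]$ converges to a nondecreasing right-continuous function $z_{T'}(u)$ at its continuity points. For $H\equiv1$, Theorem 2 shows that the left side of (4.1) tends to $z_{T'}(u)\Pi_{T'}(F)$.

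Let $h$ be the density of $\varphi(x)\varphi(y)\,dx\,dy$ with respect to $\mathfrak m$. By (1.3) and right-continuity, for $\mathfrak m$-a.e. $(x,y)$, for $W^{xy}_{T'}$-a.e. $w$ and for all $u$,
$$g(x,y,u-A(w))=h(x,y)\,e^{\lambda T'-\mu A(w)}z_{T'}(u).$$
Fix $(x,y)$ with $h(x,y)>0$ for which this holds for both $T'$ and $T$.

The bridge has full support in a connected space of paths, on which $A$ is continuous and nonconstant. So the admissible values of $A(w)$ are dense in a nontrivial interval. For each $s$, the function $\alpha\mapsto e^{-\mu\alpha}z_{T'}(s+\alpha)$ is then constant on the interior of that interval. Therefore
$$z_{T'}(u)=C_{T'}e^{\mu u},\qquad C_{T'}e^{\lambda T'}=g(x,y,0)/h(x,y)=C_Te^{\lambda T}.$$
The limit is continuous, so convergence holds for every $u$, and $C_T=1$. This proves Theorem 3 under (H), with $t=T'-T$. Monotonicity in $n$ removes the parity restriction.

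The same argument applies with $T'=T$ and $H=H(X^{k_0})$, where $H$ is a Lipschitz function of a window of bounded duration at any deterministic time $k_0$. Indeed, the uniform window avoids that window with probability tending to one, and the shift of the centre is $o(N)$. This gives
$$Z^{-1}E[H(X^{k_0});R_n\le r+uN^2]-e^{\mu u}E_Q[H(X^{k_0})]\to0.\tag{4.2}$$

**Step 3: proof of (H).** Fix $b'\in(b,\kappa)$. Choose $B_0$ larger than both $\max_{[b,b']}\mu$ and $(I+1)/(b'-b)$. Let the integer $i_*\ge0$ maximise $e^{-B_0i}Z(n,r+iN^2)$, and put $r_*=r+i_*N^2$.

By (2.3), $i_*\le(I+1)a/B_0$, so every limit point $b_*$ of $r_*/n$ lies in $[b,b']$. By maximality, $(n,r_*)$ satisfies (H). Step 2 gives, along a subsequence,
$$Z(n,r_*-N^2)/Z(n,r_*)\to e^{-\mu(b_*)}>e^{-B_0}.$$
This contradicts maximality unless $i_*=0$ for all large $n$. Hence
$$Z(n,r+iN^2)\le e^{B_0i}Z\qquad\text{for all integers }i\ge0,\tag{4.3}$$
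which implies (H) and completes the proof. ∎

Theorem 3 holds along every sequence, so it is locally uniform in $b$. By telescoping, for each $\eta>0$ there is $\delta>0$ such that
$$Z(n-m,r-j)\le CZ\exp\frac{\lambda m-\mu j+\eta(m+j)}{N^2},\qquad0\le m,j\le\delta n.\tag{4.4}$$

From now on, if a window begins at $0$ or ends at $n$, we leave that endpoint free. The exterior is then a single path, up to translation, and the inserted piece is a free walk attached to it.

## 5. Proof of Theorem 4

Take even $\ell\sim TN^2$. *Grid times* are the multiples of $\ell$ in $[0,n]$, with the last one replaced by $n$. They cut the path into *blocks*.

Consider grid times $\sigma<\tau$ that are $q$ blocks apart. The *inner* blocks are all of these except the first and the last. Let $m$ be their total length. Call the window *$\eta$-regular* if the traces $\mathcal B_i$ of the inner blocks satisfy
$$(\kappa-\eta)m\le\Big|\bigcup\mathcal B_i\Big|\le\sum|\mathcal B_i|\le(\kappa+\eta)m .$$

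**Lemma 5.1.** Let $Y\in[-\infty,\infty)$ be a function of an $\ell$-step path and a set $\Lambda$, invariant under reversal of the path. Suppose there are $\rho,\eta_1>0$ such that for large $n$, all $\eta_1$-good $\Lambda$ and all $x$,
$$E_x\exp\big(\lambda T-\mu N^{-2}|\mathcal R[0,\ell]\setminus\Lambda|+Y\big)\le e^{-\rho}.\tag{5.1}$$
Then for each small $\eta$ there is $\delta>0$ with the following property. For any $D$ and any $\tau-\sigma\le\delta n$, the $Q$-probability that the three statements below all hold is at most $C_De^{-\rho q/2}$:

- the exterior is $\eta_1$-good;
- $|S_\sigma-S_\tau|\le2DN$, or $\sigma=0$, or $\tau=n$;
- the window is not $\eta$-regular, or $\sum Y\ge0$ over the inner blocks, with positions measured from the centre of the exterior.

*Proof.* Under $P$, irregularity has probability at most $Ce^{-Bq}$, with $B$ as large as we like if $\delta$ is small. For the lower inequality this follows from (1.1), since $m^{1-2/d}\ge\delta^{-2/d}m/N^2$. For the upper one, the variables $|\mathcal B_i|/\ell$ are independent, bounded, and converge to $\kappa$ in probability.

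Let $0<\sigma<\tau<n$, and let $j=\lfloor N^{-2}|\bigcup\mathcal B_i\setminus\Lambda|\rfloor\le Cq$. The event $R_n\le r$ forces $|\Lambda|\le r-jN^2$. Close the gap with $\ell$ steps and use (4.4). This shows that the relevant exteriors have total weight at most
$$CN^dZ(n-(q-1)\ell,\ r-jN^2+\ell)\le CN^dZ\,e^{\lambda Tq-\mu j+C\eta q}.$$

On a regular window, $\sum_i|\mathcal B_i\setminus\Lambda|\le(j+1)N^2+2\eta m$. Fix the exterior, and apply (5.1) to each inner block. The last block reaches the prescribed endpoint with probability at most $CN^{-d}$. So the admissible insertions have probability at most
$$CN^{-d}\big(e^{\mu j+C\eta q-(\lambda T+\rho)q}+e^{-Bq}\big).$$
The constants in the exponents do not depend on $D$. Multiply the two bounds and sum over $j$.

If $\tau=n$, the proof is the same without the factors $N^{\pm d}$. If $\sigma=0$, reverse time. ∎

**Part 1.** Let $Y=0$ if both endpoints of the block lie outside $B(0,D_0N)$, and $Y=-\infty$ otherwise. We have $\lambda<\mu\kappa$, and $U\to\kappa$ at infinity. So Lemma 4.1 gives (5.1) for large $D_0$ and small $\eta_1$. Take $\delta$ from Lemma 5.1, small in terms of $\eta_1$.

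Call a grid time $t$ an *anchor* if $|S_t-\zeta|\le DN$ or $t\in\{0,n\}$, where $D>D_0+1$. Since $\theta=1$, Theorem 2 shows that for large $D$ there is an event $\mathcal G$ with $Q(\mathcal G)\ge1-e^{-ca}$ on which:

- consecutive anchors are at most $\delta n$ apart;
- all windows of length at most $\delta n$ have $\eta_1$-good exteriors, with centres within $\eta_1N$ of $\zeta$.

Lemma 5.1 gives
$$Q(\mathcal G,\ \sigma,\tau\text{ are consecutive anchors})\le Ce^{-cq}.\tag{5.2}$$
We also have the cruder bound
$$Q(\sigma,\tau\text{ are anchors},\ \operatorname{diam}\mathcal R[\sigma,\tau]>xN)\le Ce^{Cq-cx^2/q}.$$
Indeed, by (4.3) the exteriors have total weight at most $CN^de^{Cq}Z$, and the insertions have probability at most $CN^{-d}e^{-cx^2/q}$. The factors $N^{\pm d}$ are absent for windows at the ends.

Sum over the $O(q)$ windows of $q$ blocks that contain $k$. Use the crude bound for $q\le c'x$, with $c'$ small, and (5.2) for larger $q$. This proves part 1.

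**Part 2.** By part 1, the marginals of $X^k$ are tight, uniformly in time. Apply (4.1) with $H\equiv1$ to the deterministic window $[k-TN^2,k+TN^2]$, and compare with (4.2). Along a subsequence, the law of this window converges to a probability measure $\pi$ such that for all $u$,
$$e^{\mu u}\pi(dw)=g(x,y,u-A(w))\,\mathfrak m(dx\,dy)\,W^{xy}_{2T}(dw).$$
Hence, almost everywhere, $g(x,y,u-A(w))=e^{\mu u}g(x,y,-A(w))$ for all $u$. Taking $u=A(w)$ shows that, given its endpoints, $w$ has law proportional to $e^{-\mu A}W^{xy}_{2T}$. This is the bridge of the diffusion. By a diagonal argument we obtain a limit process with this property for all integer $T$.

The operator $\mathcal L+\lambda-\mu U$ has essential spectrum $(-\infty,\lambda-\mu\kappa]$. Its top eigenvalue $0$ is therefore isolated and simple, with eigenfunction $\varphi$. So the transition density $\mathfrak p_T(x,y)$ of the diffusion, taken with respect to $\varphi^2$, tends to $1$ locally uniformly.

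On $[-t,t]$, the bridge has density
$$\mathfrak p_{T-t}(x,w_{-t})\,\mathfrak p_{T-t}(w_t,y)/\mathfrak p_{2T}(x,y)$$
with respect to the stationary law. Let $T\to\infty$. Tightness of the endpoints and Scheffé's lemma identify the limit as the stationary diffusion.

For $k=0$, repeat the gluing argument for the window $[0,TN^2]$ with a free left end. The bridge $W_T^{xy}$ is replaced by $\int W_T^{xy}dx$. Given $w_T=y$, the limit law is thus proportional to $e^{-\mu A}\int W_T^{xy}dx$. On $[0,t]$ this is proportional to
$$\mathfrak p_{T-t}(w_t,y)\int\varphi(x)P_x^\varphi(dw)\,dx .$$
Restrict to bounded $w_t$ and let $T\to\infty$, using tightness of $y$. The limit law is proportional to $\int\varphi(x)P^\varphi_x\,dx$, as claimed.

**Part 3.** Let $m=\lfloor\varepsilon N^2\rfloor$ and $m'\in\{m,m+1\}$. The event $E_{m'}=\{|\mathcal R[m',m'+n-2m]|\le r\}$ contains $\{R_n\le r\}$. By Theorem 3 it has probability $(e^{2\lambda\varepsilon}+o(1))Z$. So $P(\cdot\mid E_{m'})$ is within $C\varepsilon$ of $Q$ in total variation.

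Under $P(\cdot\mid E_{m'})$, the increments of the three pieces of the path are independent. The outer two are free, and the middle one is a conditioned walk. The first piece meets $z_n+K$ with probability $O(N^{2-d})$. The last does so with probability $O(m^{1-d/2})$, because $S_{m'}$ has atoms of size $O(m^{-d/2})$.

Average over the two values of $m'$. Apply the local limit theorem to $S_{m'}$, and Theorem 2 and part 2 to the middle piece. This gives
$$Q(\mathcal R\cap(z_n+K)=\emptyset)=E\int g_\varepsilon(y)\,e^{-\varphi^2(x-y+X_0)\operatorname{cap}K}\,dy+O(\varepsilon)+o(1).$$
Let $\varepsilon\to0$. Vacancy probabilities determine the local law.

**Part 4.** Let $f_0\in\{0,\pm1\}$ and $V=f+f_0U$. Take
$$Y=\varepsilon\Big(N^{-2}\sum_{j=0}^\ell f(S_j/N)+f_0N^{-2}|\mathcal R[0,\ell]\setminus\Lambda|-T\int V\varphi^2-T\eta\Big).$$
By perturbation theory, the top of the spectrum of $\mathcal L+\lambda-\mu U+\varepsilon V$ is $\varepsilon\int V\varphi^2+O(\varepsilon^2)$. For bounded potentials, this is also the growth rate of the semigroup on $L^\infty$ [18, §B.5]. Choose $\varepsilon$ small and then $T$ large. Lemma 4.1 and Donsker's theorem give (5.1) for small $\eta_1\le\eta$.

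By (5.2), with high probability every interval $\mathcal J$ extends to a window between two anchors by adding $O(N^2\log n)=o(m)$ steps. Such a window has $q\gg\log n$ blocks. By Lemma 5.1 and a union bound, all these windows are $\eta$-regular and have $\sum Y<0$.

Taking $\pm f$ and $f_0=0$ gives the first limit. Taking $f=0$ and $f_0=\pm1$, and using regularity, gives
$$|\mathcal R[\mathcal J]|\sim\kappa m,\qquad|\mathcal R[\mathcal J]\setminus\mathcal R[[0,n]\setminus\mathcal J]|\sim m\int U\varphi^2 .$$
Subtracting gives the second limit. ∎

## 6. Proof of Theorem 5

Now $d\ge5$, $\ell\sim N^2$ is even, and grid times are the multiples of $\ell$. We must show that a long excursion pays a polynomial price for returning to the centre, even though its range is constrained.

### 6.1. Walks weighted by their range

For a path of $m\le n$ steps, let $R^\sharp$ be the number of times $k\le m$ such that $S_k$ is not revisited during $(k,\min(k+\ell,m)]$. Then $R^\sharp\ge R_m$.

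Put $B_1=B_0+1$, with $B_0$ from (4.3). Let $v>0$ be any function such that $\log v$ is $B_1N^{-2}$-Lipschitz. Let $P^v$ be the law proportional to $v(R^\sharp)P$. All estimates below are uniform in $m$ and $v$.

The count $R^\sharp$ is additive over time intervals, up to $O(\ell)$. This gives the following property.

> **(F)** Given all other increments, the law of $k$ consecutive increments under $P^v$ is within constant factors of $P^{v'}$, for a translate $v'$ of $v$. If $k\le TN^2$, it is within factors $C_T^{\pm1}$ of $P$.

**Lemma 6.1.** $P^v(S_{t+k}=y\mid\mathcal F_t)\le Ck^{-d/2}$.

*Proof.* By (F), we may assume that $t=0$, $k=m$, and $q=m/\ell$ is large. Apply (F) and the Gaussian bound to the last $\ell$ steps. It then suffices to show that the endpoint of a weighted walk lies in any given cube of side $N$ with probability at most $Cq^{-d/2}$.

Cut the increments into groups of $3\ell$, and assign the $d$ coordinates to the groups cyclically. To *flip* a group, change the sign of its assigned coordinate in the middle $\ell$ increments. The terms of $R^\sharp$ affected by a flip depend only on the increments of that group.

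Call a group *free* if its flip preserves $R^\sharp$ and its middle third moves by at least $N$ in the assigned coordinate. Freeness depends only on the group, and it is invariant under the flip.

We claim that $P(\text{free})\ge c$. Condition the $2h$ steps around each of the two junctions between the thirds to equal a unit vector $e$ that is fixed by the flip. The flip preserves this conditioned law. Under it, the expected number of coincidences $S_i=S_j$, with $i,j$ in the group and strictly on opposite sides of a junction, is at most
$$C\sum_t(t+1)p_t(2he)+Ch^{3-d}+C\ell^{2-d/2}\le Ch^{4-d}+o(1).$$
If there is no such coincidence before or after the flip, then $R^\sharp$ is preserved. The displacement condition has probability bounded below independently of $h$, for large $n$. Fixing $h$ large proves the claim.

By (F), under $P^v$ each group is free with probability at least $c'$, given all the others. So outside an event of probability $Ce^{-cq}$, each coordinate has at least $cq$ free groups.

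The law $P^v$ is invariant under flips of free groups. Given the orbit of the path under these flips, the $d$ coordinates of the endpoint are independent. Each is a constant plus a Rademacher sum with at least $cq$ coefficients of size at least $N$. By Erdős's Littlewood–Offord bound [10], each falls in a given interval of length $N$ with probability at most $Cq^{-1/2}$. ∎

Call a point $x$ *$\delta$-remote* for a set $\Lambda$ if $|\Lambda\cap B(x,N/\delta)|\le\delta n$. Let $\Lambda$ be $\mathcal F_t$-measurable with $|\Lambda|\le n+1$, and let $\mathcal N$ be the number of visits to $\Lambda$ from time $t$ on. We need two estimates. They play the role of the sparse-set inequality of [2].

First, by Lemma 6.1, the conditional mean of the remaining visits is always at most
$$1+\sum_k\min(1,C|\Lambda|k^{-d/2})\le C|\Lambda|^{2/d}.$$
Khasminskii's moment argument then gives
$$E^v\big[\exp\big(\mathcal N/(C|\Lambda|^{2/d})\big)\mid\mathcal F_t\big]\le2.\tag{6.1}$$

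Second, there is $\epsilon(\delta)\to0$ as $\delta\to0$ such that, if $S_t$ is $\delta$-remote for $\Lambda$,
$$E^v[\mathcal N\mid\mathcal F_t]\le\epsilon(\delta)N^2.\tag{6.2}$$
Indeed, by (F) the first $TN^2$ steps contribute at most $C_T\delta^{2/d}N^2$. By Lemma 6.1, the later steps contribute at most $CT^{1-d/2}N^2$.

Let $\mathcal N'$ count only the visits made in blocks that start, at or after time $t$, from a $\delta$-remote point. Apply (6.2) and Markov's inequality, and restart at the end of the block in which the count exceeds $N^2$. This gives
$$P^v(\mathcal N'>3jN^2\mid\mathcal F_t)\le\epsilon(\delta)^j.\tag{6.3}$$

**Lemma 6.2.** Fix a set $\Lambda$ with $|\Lambda|\le n+1$, and put
$$\Xi=R^\sharp-R_m+|\mathcal R[0,m]\cap\Lambda|.$$
Let $\mathcal S$ be the event that $S_t$ is $\delta$-remote for $\Lambda\cup\mathcal R[0,m]$ at all grid times $0<t\le m$. For every $B$ there are $\delta_0$ and $C$, independent of $\Lambda$, such that $E^v[e^{B\Xi/N^2};\mathcal S]\le C$ for all $\delta\le\delta_0$.

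*Proof.* Since $\mathcal S$ shrinks with $\delta$, one value of $\delta$ suffices. We use Le Gall's dyadic decomposition [14].

The difference $R^\sharp-R_m$ counts pairs of consecutive visits to a site that are more than $\ell$ steps apart. Bisect $[0,m]$ repeatedly. For an interval at level $h$, let $J$ count the pairs in it that are separated by its midpoint. Then $R^\sharp-R_m=\sum J$, and only levels with $2^h\le Ca$ contribute. Each $J$ is at most the number of visits of the second half of the interval to the trace of the first half.

Condition on the path before the interval. By Lemma 6.1 and (6.1),
$$E^vJ\le C\sum_{k>\ell}k^{1-d/2}\le CN^{4-d},\qquad E^ve^{J/\beta_h}\le2,\qquad\beta_h=C2^{-2h/d}N^2.$$
Put $s_h=(h+1)(h+2)$ and $t_h=2Bs_h/N^2$. Choose $h_0$ so that $t_h\beta_h\le1/2$ for all $h>h_0$. For these $h$,
$$e^{t_hJ}\le1+2t_hJ+e^{-1/(2t_h\beta_h)}e^{J/\beta_h}.$$
Condition successively on the $2^h$ intervals of each level. Then apply Hölder's inequality across levels, with exponents $s_h$. Since $a=N^{d-2}$,
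$$\log E^v\exp\Big(\frac{2B}{N^2}\sum_{\text{levels }>h_0}J\Big)\le\sum_{2^h\le Ca}2^h\Big(CBN^{2-d}+2\exp\big(-c\,2^{2h/d}/(Bs_h)\big)\Big)\le C .$$

There remain boundedly many terms: those at levels $h\le h_0$, and $|\mathcal R[0,m]\cap\Lambda|$. On $\mathcal S$, each is at most $2\ell$ plus a variable $\mathcal N'$ as in (6.3). For small $\delta$, Hölder's inequality finishes the proof. ∎

### 6.2. A single folding interval

Take $\delta\le\delta_0(10B_1)$. By Theorem 2, for all large $D$ the following event $\mathcal G$ has $Q$-probability tending to one: every point outside $B(\zeta,DN)$ is $\delta$-remote for $\mathcal R$. In this section, an *anchor* is a grid time $t$ with $|S_t-\zeta|\le DN$. We claim that for $\tau-\sigma=q\ell$,
$$Q(\mathcal G,\ \sigma,\tau\text{ are consecutive anchors})\le C_D\,q^{-9/4}.\tag{6.4}$$

Fix an exterior, including both ends of the gap, with trace $\Lambda$. Consider the first $m=(q-1)\ell$ inserted steps, and set
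$$v(u)=\exp\big(-B_1(u+|\Lambda|-r)_+/N^2\big).$$
If $R_n\le r$, then $R^\sharp+|\Lambda|-r\le\Xi$. Hence
$$\mathbf 1_{R_n\le r}\le v(R^\sharp)\,e^{B_1\Xi/N^2}.\tag{6.5}$$

Next, close the gap of the exterior with $\ell$ steps, and append a free $m$-step walk at the end. The result has length $n$ and range at most $|\Lambda|+\ell+R^\sharp$. Summing over exteriors whose gap is at most $2DN$, and using (4.3), we get
$$\sum\text{weight}\cdot E\,v(R^\sharp)\le C_DN^d\,E\,e^{-B_1(R_n-\ell-r)_+/N^2}\le C_DN^dZ.\tag{6.6}$$

On the event in (6.4), the inserted path satisfies $\mathcal S$. The last block reaches the prescribed endpoint $y$ with probability at most $CN^{-d}e^{-c|S_m-y|^2/N^2}$. By (6.5) and (6.6), the left side of (6.4) is at most
$$C_D\sup_{\Lambda,y}E^v\big[e^{B_1\Xi/N^2}e^{-c|S_m-y|^2/N^2};\mathcal S\big]\le C_D\,(q^{-d/2})^{9/10}.$$
Here we used Hölder's inequality with Lemmas 6.1 and 6.2. Since $d\ge5$, this proves (6.4).

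Let $\sigma_0$ and $\tau_0$ be the first and last anchors, and let $\varrho_n$ be the measure in Theorem 5. Along a subsequence, $(\varrho_n,\sigma_0/n,\tau_0/n)\Rightarrow(\varrho,\alpha,\alpha')$. The space marginal of $\varrho$ is $\varphi^2$. Its time marginal $\varrho_1$ has mass $\theta$ and density at most $1$.

*The density of $\varrho_1$ is $1$ on $[\alpha,\alpha']$.* By (6.4), on $\mathcal G$, the expected time spent between consecutive anchors that are more than $q_0$ blocks apart is at most
$$Cn\sum_{q>q_0}q^{-5/4}\le Cnq_0^{-1/4}.$$
Every other time in $[\sigma_0,\tau_0]$ is followed by an anchor within $q_0$ blocks. By (c), at all but an arbitrarily small fraction of these times the walk is within $O(N)$ of $\zeta$.

*There is no mass outside $[\alpha,\alpha']$.* Suppose $k>\tau_0$ or $k<\sigma_0-TN^2$. Then $X^k|_{[0,T]}$ never stays in the open ball $B(0,D)$ for two units of time. This closed set of paths has $\Pi_T$-measure tending to $0$ as $T\to\infty$, by ergodicity. Now apply Theorem 2. It follows that $\alpha'=\alpha+\theta$.

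*The measure $\varrho$ is a product.* Let $\psi\in C[0,1]$, and let $f\in C_c(\mathbb R^d)$ satisfy $\int f\varphi^2=0$. Average $f$ over windows of duration $T$. By Theorem 2 and (c),
$$|\varrho(\psi\otimes f)|\le\|\psi\|_\infty\,\Pi_T\Big(\Big|\frac1T\int_0^Tf(w_s)ds\Big|\Big).$$
The right side tends to $0$ as $T\to\infty$, by the ergodic theorem. Hence $\varrho=\varrho_1\otimes\theta^{-1}\varphi^2$.

### 6.3. The interval is uniformly located

Define
$$\alpha_n=\frac{\sum_k(k/n)\chi_0(X_0^k)}{\sum_k\chi_0(X_0^k)}-\frac\theta2 .$$
This does not depend on $D$. By §6.2, $\alpha_n-\sigma_0/n\to0$ in probability for every large $D$.

Fix $t\in(0,1)$ and $\eta>0$, and let $m$ be the last grid time before $tn$. Take $S[m,n]$ as the exterior, and insert a walk run backwards from $S_m$. There is no gap to close, so (6.6) holds with right side $CZ$, where $C$ does not depend on $D$.

On $\mathcal G\cap\{\sigma_0>m\}$, the event $\mathcal S$ holds and $S_m$ is $\delta$-remote for $\Lambda$. So (6.5), the Cauchy–Schwarz inequality, Lemma 6.2 and (6.2) give
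$$Q\big(\mathcal G,\ \sigma_0>m,\ |\mathcal R[0,m]\cap\mathcal R[m,n]|>\eta N^2\big)\le C\sqrt{\epsilon(\delta)/\eta},\tag{6.7}$$
with $C$ independent of $\delta$ and $D$.

Let $\Theta$ move the first $m$ increments to the end of the path. This map preserves $P$. If $R_n\le r$ and the intersection in (6.7) is at most $\eta N^2$, then $R_n\circ\Theta\le r+\eta N^2$. By Theorem 2 and (4.3), we may discard a set of $P$-probability $o(Z)$ and assume that both the path and its image are $o(1)$-good.

On $\{\sigma_0>m\}$, the piece $S[m,n]$ asymptotically carries the whole profile $\varphi^2$, by §6.2. Since the image is good, the translate of this piece carries the whole profile of the image too. Hence $\alpha_n\circ\Theta=\alpha_n-t+o(1)$.

Let $f$ be uniformly continuous with values in $[0,1]$, and vanish on $(-\infty,t]$. We obtain
$$E_Qf(\alpha_n)\le Z^{-1}E\big[f(\alpha_n+t);R_n\le r+\eta N^2\big]+C\sqrt{\epsilon(\delta)/\eta}+o(1).$$
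By Theorem 3, the first term on the right is at most $E_Qf(\alpha_n+t)+e^{\mu\eta}-1+o(1)$. Let $n\to\infty$, then $\delta\to0$, then $\eta\to0$. This gives
$$Ef(\alpha)\le Ef(\alpha+t).$$

So on $(0,\infty)$ the law of $\alpha$ has a nonincreasing density. In particular it has no atom at $1-\theta$. Since $Q$ is invariant under time reversal, $\alpha$ and $1-\theta-\alpha$ have the same law. Hence there is no atom at $0$, and the density is constant on $[0,1-\theta]$. Every subsequential limit is therefore the one stated in Theorem 5. ∎
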